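\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{theo}{Theorem}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\HH{\mathbb{H}^3}
\def\OO{\mathcal{O}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\fl{\mathfrak{l}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
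\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Isospectral manifolds without transplantation]{Metaplectic Constructions: isospectral hyperbolic $3$-manifolds without transplantation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct arbitrarily large families of strongly isospectral closed hyperbolic $3$-manifolds whose eigenfunctions cannot be transplanted. For any two members of a family, a positive proportion of the eigenfunctions on one of them is annihilated by every correspondence with the other. The manifolds are double covers of a single arithmetic manifold, defined by twists of the Kubota character of the metaplectic cover of $\SL_1(D)$, where $D$ is a quaternion algebra. It follows that the constructions of Sunada and Vign\'eras, even when combined, do not account for all isospectral hyperbolic $3$-manifolds. Examples occur in every arithmetic commensurability class whose invariant trace field has odd degree.
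\end{abstract}
\maketitle
\addtocontents{toc}{\protect\setcounter{tocdepth}{1}}

\section*{Introduction}

A basic problem in inverse spectral geometry is to explain how two different hyperbolic manifolds can have the same Laplace spectrum. Two mechanisms are known. Vign\'eras \cite{Vi} compared the unit groups of non-conjugate orders in a quaternion algebra. Her method applies to congruence lattices and has been extended in several directions (e.g., \cite{Ra,LV,BP}). Sunada \cite{Su} compared two covers of one orbifold which define the same permutation representation of its fundamental group. The first method is not a special case of the second (\cite{Ch}), but the two share a feature: eigenfunctions can be carried from one manifold to the other through common finite covers. In Sunada's setting this is the transplantation of Buser \cite{Bu} and B\'erard \cite{Be}. In the setting of Vign\'eras the same role is played by Hecke operators (see \cite{BP}).

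The converse problem asks whether anything else can happen. Pesce \cite{Pe} proved a converse to Sunada's theorem for generic metrics, and Zelditch \cite{Ze} studied isospectral manifolds whose Laplacians are intertwined by a Fourier integral operator. Isospectral arithmetic hyperbolic manifolds of dimension $2$ or $3$ are commensurable, by Reid \cite{Re} (see also \cite{CHLR}), so that common finite covers are plentiful. For recent work on the converse problem for congruence manifolds see Katz and McReynolds \cite{KM}. As far as we know, two questions have remained open. Does every isospectral pair of closed hyperbolic manifolds come from the two known constructions? Failing that, can the eigenfunctions at least always be transplanted?

In this work we show that in dimension $3$ the answer to both questions is negative.

Let $M_1$ and $M_2$ be closed hyperbolic $3$-manifolds. A correspondence from $M_1$ to $M_2$ is an operator $p_{2*}p_1^*:L^2(M_1)\rightarrow L^2(M_2)$, where $p_i:N\rightarrow M_i$ are finite Riemannian coverings. A transplantation is an isomorphism $L^2(M_1)\rightarrow L^2(M_2)$ which is a finite linear combination of correspondences. We say that $M_1$ and $M_2$ are strongly isospectral if they are defined by lattices $\Gamma_i<\SL_2(\C)$ such that the representations $L^2(\Gamma_i\backslash\SL_2(\C))$ are isomorphic. In this case the Laplacians on $p$-forms have the same spectrum for every $p$ (\cite{DG}).

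\begin{theo}[see Theorem~\ref{theorem:main}]\label{theo:1}
Let $\mathcal{C}$ be a commensurability class of arithmetic hyperbolic $3$-manifolds whose invariant trace field has odd degree, and let $k\geq1$. There is a closed orientable manifold $M\in\mathcal{C}$ with $2^k$ connected double covers $M_I$, indexed by $I\subset\{1,\ldots,k\}$, such that the following holds.
\begin{enumerate}[leftmargin=*]
\item The manifolds $M_I$ are strongly isospectral to one another.
\item If $J\not\subset I$, there is a closed subspace of $L^2(M_I)$, spanned by a positive proportion of the eigenfunctions, which is annihilated by every correspondence from $M_I$ to $M_J$.
\end{enumerate}
In particular for $I\ne J$, the manifolds $M_I$ and $M_J$ are not isometric and there is no transplantation between them.
\end{theo}

The class of the Weeks manifold is an example, since its invariant trace field is cubic. The parity condition is only a convenient way to ensure the assumptions of \S~\ref{The groups}. These also hold for infinitely many classes defined over $\Q(\sqrt{-3})$.

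Call two lattices linked if they are conjugate, or form a Sunada pair, or are both congruence lattices. The last case includes the examples of Vign\'eras and all their adelic variants.

\begin{theo}[see Theorem~\ref{theorem:chains}]\label{theo:2}
For $I\ne J$, the manifolds $M_I$ and $M_J$ cannot be joined by a finite chain of links.
\end{theo}

The manifolds come from covering groups. Let $D$ be the quaternion algebra of $\mathcal{C}$ and $G=\SL_1(D)$. The metaplectic double cover of $G(\A)$ is split over the rational points and also over a compact open subgroup. The quotient of the two splittings is a quadratic character $\kappa$ of a congruence lattice, and its kernel is not congruence. For $\SL_2$ such characters were discovered by Kubota \cite{Ku}, and they are central to \cite{BMS}.

When the closed geodesics with a given trace $t$ are counted with the sign $\kappa$, the result is $0$ unless $t+2$ is a square in a fixed number field (Theorem~\ref{theorem:vanishing}). Therefore one can multiply $\kappa$ by a congruence character which is trivial on these exceptional geodesics, and the spectrum will not change. We use the quadratic character of a non-split torus of $\SL_2(\F_\fp)$. It does change the representations of $\SL_2(\F_\fp)$ which occur among the eigenfunctions, by removing a cuspidal one, and this is what obstructs transplantation.

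The vanishing statement is a version of a familiar property of covering groups: genuine orbital integrals are supported on powers. It underlies Flicker's trace formula \cite{Fl}, and is related to Shimura's observation \cite{Sh} that in half-integral weight the Hecke operators of non-square index vanish. We give a direct proof in the form we need. No Shimura correspondence is used, and all results are unconditional. The method does not apply to surfaces, because the metaplectic cover of $\SL_2(\R)$ is not split.

\tableofcontents

\section{Preliminaries}\label{Preliminaries}

\subsection{The groups}\label{The groups}
Let $F\subset\C$ be a number field with exactly one complex place, given by the inclusion. Denote its ring of integers by $\OO$, its adeles by $\A$ and its finite adeles by $\A_f$. Unless stated otherwise $v$ is a finite place, with ring of integers $\OO_v\subset F_v$, uniformizer $\varpi_v$ and residue field $\F_v$.

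Let $D$ be a quaternion algebra over $F$ which is ramified at all real places, with reduced norm $\nr$ and reduced trace $\tr$. Let $R$ be the set of finite places where $D$ is ramified. The commensurability classes of arithmetic hyperbolic $3$-manifolds correspond to such pairs $(F,D)$, and $F$ is the invariant trace field (\cite[Chapter~8]{MR}). Throughout we assume the following.
\begin{enumerate}[label=(A\arabic*),leftmargin=*]
\item\label{A1} The set $R$ is not empty.
\item\label{A2} The extension $F(\sqrt{-1})/F$ is ramified at some finite place.
\item\label{A3} No ring automorphism of $D$ restricts to complex conjugation on $F$.
\end{enumerate}

These conditions hold whenever $[F:\Q]$ is odd. Indeed in this case the number of real places is odd, while $D$ is ramified at an even number of places. Some $v|2$ has odd ramification index over $\Q_2$, so that $F_v(\sqrt{-1})/F_v$ is ramified. Finally $F$ is not stable under complex conjugation, for otherwise its degree would be even. The conditions also hold if $F=\Q(\sqrt{-3})$ and $R$ is not stable under complex conjugation.

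Fix a maximal order $\mathcal{D}\subset D$. For $v\notin R$ identify $(D_v,\mathcal{D}_v)$ with $(\Mat_2(F_v),\Mat_2(\OO_v))$. Let $N_v$ be the normalizer of $\mathcal{D}_v$ in $D_v^*$. If $v\in R$, then $N_v=D_v^*$ and $\nr(N_v)=F_v^*$. Otherwise $N_v=F_v^*\GL_2(\OO_v)$, and $\nr(N_v)$ consists of the elements of even valuation.

Let $G=\SL_1(D)$ and fix an embedding of $F$-algebras $D\subset\Mat_2(\C)$. For a compact open subgroup $U<G(\A_f)$, put $\Gamma(U)=G(F)\cap U$. This is a lattice in $\SL_2(\C)$, which is cocompact because $D$ is a division algebra. We use two standard facts (\cite[Chapter~7]{MR}). The group $G(F)$ is dense in $G(\A_f)$ (strong approximation). Every element of $F^*$ which is positive at the real places belongs to $\nr(D^*)$.

Fix $\fq\in R$. Let $L$ be the maximal abelian extension of $F$ of exponent dividing $2$ which is unramified at all finite places and in which $\fq$ splits completely. By class field theory, $\Gal(L/F)$ is the quotient of the narrow class group of $F$ by the squares and the class of $\fq$. By \ref{A2}, $\sqrt{-1}\notin L$.

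\subsection{Correspondences}\label{Correspondences}
Let $\Sigma_1$ and $\Sigma_2$ be commensurable cocompact lattices in $\Isom(\HH)$, and let $g$ belong to their commensurator. For $f\in L^2(\Sigma_1\backslash\HH)$, the function $\gamma\mapsto f(g\gamma z)$ on $\Sigma_2$ is left-invariant under a subgroup of finite index. Let $T_gf(z)$ be its mean value. This defines a bounded operator
\begin{align*}
T_g:L^2(\Sigma_1\backslash\HH)\rightarrow L^2(\Sigma_2\backslash\HH),
\end{align*}
which commutes with the Laplacians. A composition of two such operators is a linear combination of such operators.

Every correspondence is a linear combination of operators $T_g$. To see this, write a component of the common cover as $\Sigma\backslash\HH$ with $\Sigma<\Sigma_2$. The map to $\Sigma_1\backslash\HH$ is induced by an isometry $g$ such that $g\Sigma g^{-1}<\Sigma_1$, and the component contributes $[\Sigma_2:\Sigma]T_g$.

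\begin{lemma}\label{lemma:commensurator}
The commensurator of the image of $\Gamma(U)$ in $\Isom(\HH)$ is $D^*/F^*$.
\end{lemma}
\begin{proof}
It clearly contains $D^*/F^*$. Conversely, an isometry acts on $\SL_2(\C)$ through an automorphism $\alpha$ of $\Mat_2(\C)$ of the form $x\mapsto axa^{-1}$ or $x\mapsto a\overline{x}a^{-1}$. If the isometry belongs to the commensurator, $\alpha$ maps a subgroup of finite index of $\Gamma(U)$ into $\pm\Gamma(U)$. Such a subgroup spans $D$ over $\Q$ (see \cite[Chapter~8]{MR}), hence $\alpha(D)=D$. The second form is excluded by \ref{A3}. Thus $\alpha|_D$ is $F$-linear, and it is inner by the Skolem--Noether Theorem.
\end{proof}

\subsection{Representations of $\SL_2(\F_q)$}\label{finite groups}
Let $q\equiv3\,(4)$ be a prime power. Embed $\F_{q^2}$ in $\Mat_2(\F_q)$ and let $T=\F_{q^2}^*\cap\SL_2(\F_q)$. This is a cyclic group of order $q+1$. Let $\chi$ be its character of order $2$, and note that $\chi(-1)=1$. Since the determinant maps $\F_{q^2}^*$ onto $\F_q^*$,
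\begin{align}\label{eq:GL2 and torus}
\GL_2(\F_q)=\SL_2(\F_q)\cdot\F_{q^2}^*,\qquad\text{where $\F_{q^2}^*$ centralizes $T$.}
\end{align}

\begin{lemma}\label{lemma:chi}
If $x\in T$ and $\tr x+2$ is a square in $\F_q$ (possibly $0$), then $\chi(x)=1$.
\end{lemma}
\begin{proof}
Regard $x$ as an element of $\F_{q^2}$, so that $x^q=x^{-1}$ and $\chi(x)=x^{(q+1)/2}$. We can assume $x\ne-1$. Then $\tr x+2=(1+x)^2/x$ is nonzero and $(1+x)^{q-1}=x^{-1}$. Hence
$(\tr x+2)^{(q-1)/2}=x^{-(q+1)/2}=\chi(x)$.
\end{proof}

Let $\omega$ be one of the two irreducible cuspidal representations of $\SL_2(\F_q)$ of dimension $(q-1)/2$. Recall that cuspidality means $\omega$ has no nonzero vector fixed by a conjugate of the upper triangular unipotent subgroup. The character of $\omega$ equals $(q-1)/2$ at $\pm1$, and $-\chi(x)$ at $x\in T-\{\pm1\}$ (see the character table in \cite[Chapter~5]{Bo}). Because $\sum_{x\ne\pm1}\chi(x)=-2$, we obtain
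\begin{align}\label{eq:omega on T}
\dim\Hom_T(1,\omega)=\frac{(q-1)+2}{q+1}=1,\qquad \dim\Hom_T(\chi,\omega)=\frac{(q-1)-(q-1)}{q+1}=0.
\end{align}

\subsection{Covering groups}\label{Covering groups}
Let $\mu_2=\{\pm1\}$. All splittings of topological groups below are continuous homomorphisms. We need the following known result.

\begin{theorem}\label{theorem:cover}
There is a topological central extension
\begin{align*}
1\rightarrow\mu_2\rightarrow\widetilde{G}(\A)\rightarrow G(\A)\rightarrow1
\end{align*}
and a splitting $\sigma_{\A}:G(F)\rightarrow\widetilde{G}(\A)$ with the following properties.
\begin{enumerate}[leftmargin=*]
\item The preimages $\widetilde{G}_v$ of the groups $G(F_v)$, for all places $v$, commute with one another. The group $\widetilde{G}(\A)$ is their restricted product, with respect to splittings of $\SL_2(\OO_v)$ for almost all $v$, with the copies of $\mu_2$ identified.
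\item\label{it:local} For finite $v\notin R$, $\widetilde{G}_v$ is the metaplectic double cover of $\SL_2(F_v)$. It is not split, but it is split over $\SL_2(\OO_v)$ when $v\nmid2$.
\item\label{it:action} For each $g\in D^*$, conjugation by $g$ lifts to a topological automorphism $x\mapsto{}^gx$ of $\widetilde{G}(\A)$, such that ${}^g\sigma_{\A}(\gamma)=\sigma_{\A}(g\gamma g^{-1})$ for all $\gamma\in G(F)$.
\end{enumerate}
\end{theorem}

To obtain this extension, take the central extension of $G$ by $K_2$ which Brylinski and Deligne \cite[\S~4]{BD} attach to the quadratic form with value $1$ on the coroots. Then push it out by the quadratic Hilbert symbols (\cite[\S~10]{BD}, see also \cite{De}). For \eqref{it:local} see \cite{Mo}. The extension by $K_2$ is determined by its quadratic form and has no nontrivial automorphisms (\cite[Theorem~4.7]{BD}). Hence every $F$-automorphism of $G$ lifts to it, which gives \eqref{it:action}.

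The archimedean factor of $G(\A)$ is a product of $\SL_2(\C)$ and copies of $\SU(2)$. It is connected and simply connected, so the extension has a unique splitting over it. Dividing $\sigma_{\A}$ by this splitting, we obtain a homomorphism
\begin{align}\label{eq:sigma}
\sigma:G(F)\rightarrow\widetilde{G}(\A_f),\qquad {}^g\sigma(\gamma)=\sigma(g\gamma g^{-1})\quad(g\in D^*),
\end{align}
which lifts the inclusion $G(F)<G(\A_f)$.

\subsection{Local coverings}\label{Local coverings}
Let $S=R\cup\{v:v|2\}$. For each $v$ we define a compact open subgroup $K_v<G(F_v)$ and a splitting $s_v:K_v\rightarrow\widetilde{G}_v$.

If $v\notin S$, put $K_v=\SL_2(\OO_v)$. This group is generated by two pro-$p$ subgroups with $p$ odd, so it has no character of order $2$. Let $s_v$ be its unique splitting.

If $v\in S$, choose $n\geq1$ so large that $\widetilde{G}_v$ is split over $K_v'=G(F_v)\cap(1+16\varpi_v^n\mathcal{D}_v)$. Let $K_v$ be the intersection of the kernels of all continuous homomorphisms $K_v'\rightarrow\mu_2$. It is open, because $K_v'$ is topologically finitely generated. All splittings of $K_v'$ have the same restriction to $K_v$, and we denote this restriction by $s_v$.

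In both cases $N_v$ normalizes $K_v$, and $s_v$ was defined without making a choice. Therefore
\begin{align}\label{eq:invariance of s_v}
{}^gs_v(x)=s_v(gxg^{-1}),\qquad\forall\, x\in K_v,\quad g\in D^*\cap N_v.
\end{align}

For $v\notin S$, let $\mathcal{I}_v<K_v$ be the subgroup of matrices which are upper triangular modulo $\varpi_v$. It has a unique character $\xi_v$ of order $2$, namely the quadratic residue symbol of either diagonal entry.

\subsection{The Kubota character}\label{Kubota character}
Put $K=\prod_vK_v$, $s=\prod_vs_v$ and $\Lambda=\Gamma(K)$. Define a character $\kappa:\Lambda\rightarrow\mu_2$ by
\begin{align*}
\sigma(\gamma)=\kappa(\gamma)s(\gamma).
\end{align*}
The group $\Lambda$ is torsion-free, because $(\zeta-1)/4$ is not integral at any place above $2$ for a root of unity $\zeta\ne1$. In particular $-1\notin\Lambda$. We identify $\Lambda$ with its image in $\Isom(\HH)$, which acts freely on $\HH$.

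For $g\in D^*$, define a continuous character $\xi_g:K\cap g^{-1}Kg\rightarrow\mu_2$ by ${}^gs(x)=\xi_g(x)s(gxg^{-1})$. It is the product of its restrictions $\xi_{g,v}$ to the groups $K_v\cap g^{-1}K_vg$. By \eqref{eq:sigma} and \eqref{eq:invariance of s_v},
\begin{align}
\label{eq:conjugation of kappa}&\kappa(g\gamma g^{-1})=\xi_g(\gamma)\kappa(\gamma),\qquad\forall\,\gamma\in\Lambda\cap g^{-1}\Lambda g,\\
\label{eq:xi trivial}&g\in N_v\ \Rightarrow\ \xi_{g,v}=1.
\end{align}

For $\fl\notin S$ put $\Lambda_0(\fl)=\Lambda\cap\mathcal{I}_\fl$. The following lemma describes the effect of an Atkin--Lehner element on $\kappa$.

\begin{lemma}\label{lemma:AL}
Assume $\fl\notin S$ splits completely in $L$. There is $g\in D^*$ which normalizes $\mathcal{I}_\fl$, belongs to $N_v$ for all $v\ne\fl$, and satisfies
\begin{align*}
\kappa(g\gamma g^{-1})=\xi_\fl(\gamma)\kappa(\gamma),\qquad\forall\,\gamma\in\Lambda_0(\fl).
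\end{align*}
\end{lemma}
\begin{proof}
By the description of $\Gal(L/F)$, there is $a\in F^*$ which is positive at the real places, has odd valuation at $\fl$ and has even valuation at all $v\ne\fl,\fq$. Choose $y=(y_v)\in(D\otimes\A_f)^*$ with $\nr(y_v)=a$ for all $v$, such that $y_v\in N_v$ for $v\ne\fl$ and
\begin{align*}
y_\fl\in F_\fl^*\left(\begin{smallmatrix}0&1\\\varpi&0\end{smallmatrix}\right)
\end{align*}
for a suitable uniformizer $\varpi$. Write $a=\nr(g_0)$ with $g_0\in D^*$. Then $g_0^{-1}y\in G(\A_f)$, so by strong approximation there is
\begin{align*}
g\in g_0G(F)\cap y\Big(\mathcal{I}_\fl\times\prod_{v\ne\fl}K_v\Big).
\end{align*}
This element belongs to $N_v$ for $v\ne\fl$ and normalizes $\mathcal{I}_\fl$, and $K_\fl\cap g^{-1}K_\fl g=\mathcal{I}_\fl$. By \eqref{eq:conjugation of kappa} and \eqref{eq:xi trivial}, it remains to show $\xi_{g,\fl}\ne1$.

Transport $s_\fl$ by $g$ to a splitting of $g^{-1}K_\fl g$. If $\xi_{g,\fl}=1$, this splitting agrees with $s_\fl$ on $\mathcal{I}_\fl$. But $\SL_2(F_\fl)$ is the amalgam of $K_\fl$ and $g^{-1}K_\fl g$ along $\mathcal{I}_\fl$ (\cite[\S~II.1.4]{Se}). The two splittings would then extend to a splitting of $\SL_2(F_\fl)$, contradicting Theorem~\ref{theorem:cover}~\eqref{it:local}.
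\end{proof}

\begin{proposition}\label{proposition:density}
Let $U<K$ be an open subgroup and $\phi:U\rightarrow\mu_2$ be a continuous character. The kernel of $\kappa\phi$ in $\Gamma(U)$ has index $2$ and is dense in $U$.
\end{proposition}
\begin{proof}
First we show that $\kappa$ is nontrivial on $\Gamma(U')$, for every open $U'<K$. We can shrink $U'$ and assume $U'=\prod_vU_v'$, where each $U_v'$ is normalized by $N_v$. Choose $\fl\notin S$ which splits completely in $L$ and satisfies $U_\fl'=K_\fl$. The element $g$ of Lemma~\ref{lemma:AL} normalizes $\Gamma(U')\cap\mathcal{I}_\fl$. If $\kappa$ were trivial on this group, $\xi_\fl$ would be trivial on it as well. This is impossible, since the group is dense in $\mathcal{I}_\fl$.

Now let $U'<\ker\phi$ be open. Each coset of $U'$ in $U$ contains a coset of $\Gamma(U')$, on which $\kappa\phi$ takes both values. The result follows.
\end{proof}

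\section{Twisted length spectra}\label{Twisted length spectra}

\subsection{Definition and basic properties}
Let $\Sigma<\Lambda$ be a subgroup of finite index. Each $\gamma\in\Sigma-\{1\}$ is loxodromic, and its centralizer $\Sigma_\gamma$ is infinite cyclic. Let $\ell_\Sigma(\gamma)$ be the translation length of a generator of $\Sigma_\gamma$. For a class function $\phi$ on $\Sigma$ and $t\in\OO-\{\pm2\}$, define
\begin{align*}
m_\Sigma(t,\phi)=\sum_{[\gamma]:\,\tr\gamma=t}\ell_\Sigma(\gamma)\phi(\gamma).
\end{align*}
The sum is over the conjugacy classes of $\Sigma$ with trace $t$, and is finite. If $g\in D^*$ normalizes $\Sigma$, it permutes these classes and preserves $\ell_\Sigma$. Thus
\begin{align}\label{eq:m conjugation}
m_\Sigma(t,\phi^g)=m_\Sigma(t,\phi),\qquad \phi^g(\gamma)=\phi(g\gamma g^{-1}).
\end{align}
For a subgroup $\Sigma'<\Sigma$ of finite index and a class function $\phi$ on $\Sigma'$,
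\begin{align}\label{eq:m induction}
m_{\Sigma'}(t,\phi)=m_\Sigma(t,\Ind_{\Sigma'}^{\Sigma}\phi).
\end{align}
Indeed the classes of $\Sigma'$ contained in the $\Sigma$-class of $\gamma$ correspond to the orbits of $\Sigma_\gamma$ on the fixed points of $\gamma$ in $\Sigma/\Sigma'$. The orbit of $x\Sigma'$ has $\ell_{\Sigma'}(x^{-1}\gamma x)/\ell_\Sigma(\gamma)$ elements.

\begin{lemma}\label{lemma:trace formula}
Let $\Sigma_1,\Sigma_2<\Lambda$ have the same finite index. If $m_{\Sigma_1}(t,1)=m_{\Sigma_2}(t,1)$ for all $t\in\OO-\{\pm2\}$, then $L^2(\Sigma_1\backslash\SL_2(\C))\cong L^2(\Sigma_2\backslash\SL_2(\C))$.
\end{lemma}
\begin{proof}
This is the criterion of DeTurck and Gordon \cite{DG}. Loxodromic elements with the same trace are conjugate in $\SL_2(\C)$, and the covolume of $\Sigma_\gamma$ in the centralizer of $\gamma$ in $\SL_2(\C)$ is a fixed multiple of $\ell_\Sigma(\gamma)$. By the Selberg trace formula, $h\in C_c^\infty(\SL_2(\C))$ acts on $L^2(\Sigma\backslash\SL_2(\C))$ with trace
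\begin{align*}
\vol(\Sigma\backslash\SL_2(\C))h(1)+\sum_tm_\Sigma(t,1)O_t(h),
\end{align*}
where $O_t(h)$ is an orbital integral which does not depend on $\Sigma$. Hence the two representations have the same character.
\end{proof}

\subsection{The vanishing theorem}
Let $P$ be a finite set of finite places, disjoint from $S$. Let $\phi$ be a function on $\prod_{\fp\in P}\SL_2(\F_\fp)$ which is invariant under conjugation by $\prod_{\fp\in P}\GL_2(\F_\fp)$. By reduction we regard $\phi$ as a class function on $\Lambda$.

\begin{theorem}\label{theorem:vanishing}
Let $t\in\OO-\{\pm2\}$. If $t+2$ is not a square in $L$, then $m_\Lambda(t,\kappa\phi)=0$.
\end{theorem}
\begin{proof}
We can assume $t=\tr\gamma$ for some $\gamma\in\Lambda$, otherwise the sum is empty. First we claim that $t-2$ is not a square in $L$ either. By the definition of $K_\fq$, the element $t+2$ belongs to $4(1+4\varpi_\fq\OO_\fq)$, so it is a square in $F_\fq$. On the other hand $t^2-4$ is not a square in $F_\fq$, because $\gamma$ is a non-central element of the division algebra $D_\fq$. Hence $t-2$ is not a square in $F_\fq$. Since $L$ embeds in $F_\fq$ over $F$, the claim follows.

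The field $L'=L(\sqrt{t+2},\sqrt{t-2})$ is abelian over $F$. A group is never the union of two proper subgroups, so some element of $\Gal(L'/L)$ moves both square roots. By the Chebotarev Density Theorem, there is a place $\fl\notin S\cup P$ which splits completely in $L$, such that $t+2$ and $t-2$ are both non-squares in $\F_\fl^*$.

Now $t^2-4$ is a nonzero square in $\F_\fl$. Thus every element of $\Lambda$ with trace $t$ has two distinct eigenvalues $\lambda^{\pm1}\in\F_\fl^*$. These are non-squares, because $t+2=(\lambda+1)^2/\lambda$ in $\F_\fl$. By strong approximation, $\Lambda/\Lambda_0(\fl)$ is the projective line over $\F_\fl$. Therefore
\begin{align}\label{eq:induced values}
(\Ind_{\Lambda_0(\fl)}^{\Lambda}1)(\gamma)=2,\qquad (\Ind_{\Lambda_0(\fl)}^{\Lambda}\xi_\fl)(\gamma)=-2,\qquad\forall\,\gamma\in\Lambda\text{ with }\tr\gamma=t.
\end{align}

Let $g$ be the element of Lemma~\ref{lemma:AL}. It normalizes $\Lambda_0(\fl)$. It also preserves $\phi$, because $g\in N_\fp$ for $\fp\in P$. Hence $(\kappa\phi)^g=\xi_\fl\kappa\phi$ on $\Lambda_0(\fl)$. Using \eqref{eq:m conjugation}, \eqref{eq:m induction} and \eqref{eq:induced values},
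\begin{align*}
2m_\Lambda(t,\kappa\phi)=m_{\Lambda_0(\fl)}(t,\kappa\phi)=m_{\Lambda_0(\fl)}(t,\xi_\fl\kappa\phi)=-2m_\Lambda(t,\kappa\phi).
\end{align*}
This completes the proof.
\end{proof}

\section{The double covers}\label{The double covers}
Let $k\geq1$. Since $\sqrt{-1}\notin L$, there are infinitely many places of $F$ which split completely in $L$ and are inert in $F(\sqrt{-1})$. Choose distinct such places $\fp_1,\ldots,\fp_k$ outside $S$. Then $q_i=|\F_{\fp_i}|\equiv3\,(4)$.

Let $T_i<\SL_2(\F_{\fp_i})$ and $\chi_i$ be the torus and character of \S~\ref{finite groups}, and let $H_i<K_{\fp_i}$ be the preimage of $T_i$. Put
\begin{align*}
H=\prod_{i=1}^kH_i\times\prod_{v\ne\fp_1,\ldots,\fp_k}K_v,\qquad \Gamma=\Gamma(H),\qquad M=\Gamma\backslash\HH.
\end{align*}
For $I\subset\{1,\ldots,k\}$, the product $\chi_I=\prod_{i\in I}\chi_i$ is a character of $H$. Define
\begin{align*}
\Gamma_I=\{\gamma\in\Gamma:\kappa(\gamma)\chi_I(\gamma)=1\},\qquad M_I=\Gamma_I\backslash\HH.
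\end{align*}
These are closed orientable hyperbolic $3$-manifolds.

A lattice in $\Isom(\HH)$ which is commensurable with $\Lambda$ is called congruence if it contains the image of $\Gamma(U)$ for some compact open $U$. By Lemma~\ref{lemma:commensurator}, this property is preserved under conjugation by the commensurator. For a closed subspace $W\subset L^2(M_I)$ spanned by eigenfunctions, let $\mathcal{N}_W(x)$ be the number of eigenvalues of the Laplacian on $W$ which are at most $x$, counted with multiplicity.

We can now state the main result.

\begin{theorem}\label{theorem:main}
Assume \ref{A1}--\ref{A3}. The manifolds $M_I$ have the following properties.
\begin{itemize}[leftmargin=*]
\item Non-congruence: $[\Gamma:\Gamma_I]=2$, and $\Gamma_I$ is not a congruence lattice.
\item Isospectrality: for all $I$ and $J$,
\begin{align}\label{eq:isospectral}
L^2(\Gamma_I\backslash\SL_2(\C))\cong L^2(\Gamma_J\backslash\SL_2(\C)).
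\end{align}
\item No transplantation: for each $i\notin I$ there is a closed subspace $W=W_{I,i}\subset L^2(M_I)$, spanned by eigenfunctions, such that
\begin{align}\label{eq:proportion}
\lim_{x\to\infty}\frac{\mathcal{N}_W(x)}{\mathcal{N}_{L^2(M_I)}(x)}=\frac1{4q_i}.
\end{align}
If $i\in J$, every correspondence from $M_I$ to $M_J$ vanishes on $W$.
\end{itemize}
\end{theorem}

This implies Theorem~\ref{theo:1}. For its last assertion, note that an isometry is a transplantation and that $I\ne J$ implies $J\not\subset I$ or $I\not\subset J$. Also the adjoint of a transplantation is a transplantation in the opposite direction.

\section{Proof of Theorem~\ref{theorem:main}}\label{proof of main}

\subsection{Non-congruence}
The index is $2$ by Proposition~\ref{proposition:density}. Suppose the image of $\Gamma_I$ in $\Isom(\HH)$ contains the image of $\Gamma(U)$. We can assume $U<H$. Since $\Lambda$ embeds in $\Isom(\HH)$, we then have $\Gamma(U)<\Gamma_I$. This contradicts Proposition~\ref{proposition:density}.

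\subsection{Isospectrality}
Because $\Ind_{\Gamma_I}^{\Gamma}1=1+\kappa\chi_I$, identity \eqref{eq:m induction} gives
\begin{align*}
m_{\Gamma_I}(t,1)=m_\Gamma(t,1)+m_\Gamma(t,\kappa\chi_I).
\end{align*}
By Lemma~\ref{lemma:trace formula}, it suffices to show that $m_\Gamma(t,\kappa\chi_I)$ is independent of $I$, for each $t\in\OO-\{\pm2\}$.

Assume $t+2$ is not a square in $L$. By \eqref{eq:m induction}, $m_\Gamma(t,\kappa\chi_I)=m_\Lambda(t,\kappa\phi)$ with $\phi=\Ind_\Gamma^\Lambda\chi_I$. According to strong approximation, $\phi$ is the character of $\prod_i\SL_2(\F_{\fp_i})$ induced from the character $\chi_I$ of $\prod_iT_i$. It is invariant under conjugation by $\prod_i\GL_2(\F_{\fp_i})$, by \eqref{eq:GL2 and torus}. Theorem~\ref{theorem:vanishing} now shows $m_\Gamma(t,\kappa\chi_I)=0$ for all $I$.

Assume $t+2$ is a square in $L$. Each $\fp_i$ splits completely in $L$, so $t+2$ is a square in $\F_{\fp_i}$. By Lemma~\ref{lemma:chi}, $\chi_I(\gamma)=1$ for every $\gamma\in\Gamma$ with trace $t$. Hence $m_\Gamma(t,\kappa\chi_I)=m_\Gamma(t,\kappa)$ for all $I$. This proves \eqref{eq:isospectral}.

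\subsection{The subspace $W$}\label{The subspace W}
Fix $i\notin I$. Write $\fp$, $q$, $T$ and $\chi$ for $\fp_i$, $q_i$, $T_i$ and $\chi_i$. Let $H'$ be the group obtained from $H$ by replacing the factor $H_i$ with $K_\fp$, and put $\Gamma'=\Gamma(H')$. By strong approximation, $\Gamma'$ maps onto $\SL_2(\F_\fp)$ and $[\Gamma':\Gamma]=q(q-1)$. Since $i\notin I$, the character $\chi_I$ is defined on $H'$ and is trivial on $K_\fp$.

Realize the representation $\omega$ of \S~\ref{finite groups} unitarily on a space $V$, and consider the representation
\begin{align*}
\rho=\kappa\chi_I\otimes\omega
\end{align*}
of $\Gamma'$. Let $\mathcal{E}$ be the space of smooth functions $\Phi:\HH\rightarrow V$ such that $\Phi(\gamma z)=\rho(\gamma)\Phi(z)$ for all $\gamma\in\Gamma'$. By \eqref{eq:omega on T}, there is a nonzero vector $e\in V$ fixed by $T$. For $\Phi\in\mathcal{E}$ define
\begin{align*}
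f_\Phi(z)=\langle\Phi(z),e\rangle.
\end{align*}
The vector $e$ is fixed by $\rho(\Gamma_I)$, so $f_\Phi$ is a function on $M_I$. The map $\Phi\mapsto f_\Phi$ commutes with the Laplacians. It is also injective: if $f_\Phi=0$, then $\Phi(z)$ is orthogonal to $\rho(\gamma)e$ for all $\gamma\in\Gamma'$, and these vectors span $V$ because $\omega$ is irreducible.

Let $W$ be the closed span of the functions $f_\Phi$, where $\Phi$ varies over the eigenfunctions in $\mathcal{E}$. The space $\mathcal{E}$ consists of the sections of a flat unitary bundle of rank $(q-1)/2$ over $\Gamma'\backslash\HH$, and $M_I$ covers this manifold with degree $2q(q-1)$. By Weyl's law, the limit in \eqref{eq:proportion} exists and equals
\begin{align*}
\frac{(q-1)/2}{2q(q-1)}=\frac1{4q}.
\end{align*}

\subsection{Vanishing of correspondences}\label{Vanishing of correspondences}
Keep the notation of \S~\ref{The subspace W} and assume $i\in J$. By \S~\ref{Correspondences}, it suffices to prove that $T_g:L^2(M_I)\rightarrow L^2(M_J)$ annihilates $f_\Phi$, for all $g\in D^*$ and $\Phi\in\mathcal{E}$. Put
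\begin{align*}
U=H\cap g^{-1}H'g,\qquad \Sigma=\Gamma_J\cap g^{-1}\Gamma'g.
\end{align*}
Then $\Sigma$ is the kernel of $\kappa\chi_J$ in $\Gamma(U)$, and by Proposition~\ref{proposition:density} it is dense in $U$. Let $\rho^g(\delta)=\rho(g\delta g^{-1})$ for $\delta\in\Sigma$. This is a representation of $\Sigma$ with finite image.

By definition, $T_gf_\Phi(z)$ is the mean value of $\langle\Phi(g\gamma z),e\rangle$ over $\gamma\in\Gamma_J$. For $\delta\in\Sigma$,
\begin{align*}
\Phi(g\delta\gamma z)=\rho^g(\delta)\Phi(g\gamma z).
\end{align*}
Averaging over $\Sigma$ first, we see that $T_gf_\Phi=0$ provided $\rho^g$ has no nonzero fixed vector.

On $\Sigma$ we have $\kappa=\chi_J$. Together with \eqref{eq:conjugation of kappa} this gives
\begin{align*}
\rho^g(\delta)=\chi_J(\delta)\,\xi_g(\delta)\,\chi_I(g\delta g^{-1})\,\omega(g\delta g^{-1}).
\end{align*}
The right hand side extends to a continuous representation of $U$. Since $\Sigma$ is dense in $U$, a vector fixed by $\Sigma$ is fixed by $U$. In particular it is fixed by the factor $U_\fp=H_i\cap g^{-1}K_\fp g$. Because $i\in J$ and $i\notin I$, this factor acts by
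\begin{align}\label{eq:local action}
x\mapsto\chi(x)\,\xi_{g,\fp}(x)\,\omega(gxg^{-1}).
\end{align}
We show that \eqref{eq:local action} has no nonzero fixed vector. There are two cases.

Assume $g\in N_\fp$. Then $U_\fp=H_i$, and $\xi_{g,\fp}=1$ by \eqref{eq:xi trivial}. Conjugation by $g$ acts on $\SL_2(\F_\fp)$ through an element of $\GL_2(\F_\fp)$. By \eqref{eq:GL2 and torus}, the representation $x\mapsto\omega(gxg^{-1})$ of $T$ is isomorphic to $\omega|_T$. Thus \eqref{eq:local action} is isomorphic to $\chi\otimes\omega|_T$, which has no nonzero fixed vector by \eqref{eq:omega on T}.

Assume $g\notin N_\fp$. By the Cartan decomposition, $g\in F_\fp^*\,k_1\diag(1,\varpi_\fp^n)k_2$ with $k_1,k_2\in\GL_2(\OO_\fp)$ and $n\geq1$. For $b\in\OO_\fp$ put
\begin{align*}
x_b=k_2^{-1}\begin{pmatrix}1&\varpi_\fp^nb\\0&1\end{pmatrix}k_2,\qquad\text{so that}\qquad gx_bg^{-1}=k_1\begin{pmatrix}1&b\\0&1\end{pmatrix}k_1^{-1}.
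\end{align*}
The elements $x_b$ are congruent to $1$ modulo $\fp$, hence they belong to $U_\fp$. They form a pro-$p$ group with $p$ odd, on which the quadratic characters $\chi$ and $\xi_{g,\fp}$ are trivial. The reductions of the elements $gx_bg^{-1}$ form a conjugate of the upper triangular unipotent subgroup of $\SL_2(\F_\fp)$. Since $\omega$ is cuspidal, there is again no nonzero fixed vector.

The proof of Theorem~\ref{theorem:main} is complete. \qed

\begin{remark}
One can see where the eigenvalues of $W$ reappear. Let $\omega^{\pm}$ be the two choices for $\omega$, and let $\mathrm{St}$ be the Steinberg representation of $\SL_2(\F_q)$. The character table gives
\begin{align*}
\Ind_T^{\SL_2(\F_q)}1-\Ind_T^{\SL_2(\F_q)}\chi=1+\omega^++\omega^--\mathrm{St}.
\end{align*}
Thus for $k=1$, \eqref{eq:isospectral} says that the flat bundles $\kappa\otimes(1\oplus\omega^+\oplus\omega^-)$ and $\kappa\otimes\mathrm{St}$ over $\Lambda\backslash\HH$ are isospectral. This is consistent with Waldspurger's packets for the metaplectic cover of $\SL_2$ (\cite{Wa}), in which an odd Weil representation is paired with a special representation.
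\end{remark}

\section{The constructions of Sunada and Vign\'eras}\label{Sunada and Vigneras}
Let $\Sigma_1$ and $\Sigma_2$ be cocompact lattices in $\Isom(\HH)$, possibly with torsion. They form a Sunada pair if both are contained in a lattice $\Sigma$ and the representations $\C[\Sigma/\Sigma_1]$ and $\C[\Sigma/\Sigma_2]$ of $\Sigma$ are isomorphic. Recall that $\Sigma_1$ and $\Sigma_2$ are linked if they are conjugate in $\Isom(\HH)$, or form a Sunada pair, or are both congruence arithmetic lattices.

\begin{theorem}\label{theorem:chains}
If $I\ne J$, there is no finite sequence of lattices starting with $\Gamma_I$ and ending with $\Gamma_J$ in which consecutive terms are linked.
\end{theorem}
\begin{proof}
Suppose there is such a sequence. By symmetry we can assume $J\not\subset I$.

Consider a Sunada pair $\Sigma_1,\Sigma_2<\Sigma$. The two isomorphic representations have the same kernel $\Sigma_0$, which is the intersection of finitely many conjugates of $\Sigma_1$, and also of finitely many conjugates of $\Sigma_2$. Hence if one of $\Sigma_1,\Sigma_2$ is congruence, so is $\Sigma_0$ and therefore so is the other. Moreover
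\begin{align*}
L^2(\Sigma_j\backslash\HH)=\Hom_{\Sigma}(\C[\Sigma/\Sigma_j],L^2(\Sigma_0\backslash\HH)),\qquad j=1,2.
\end{align*}
An isomorphism between the permutation representations then induces an isomorphism $L^2(\Sigma_1\backslash\HH)\rightarrow L^2(\Sigma_2\backslash\HH)$, which is a linear combination of the operators $T_g$ with $g\in\Sigma$. This is the transplantation of \cite{Bu,Be}.

By Theorem~\ref{theorem:main}, $\Gamma_I$ is not congruence. It follows inductively that no term of the sequence is congruence, so that each link is a conjugation or a Sunada pair. After conjugating the terms, we can assume that all of them are commensurable with $\Lambda$ and that all conjugations are by elements of the commensurator. Composing the isomorphisms attached to the links, we obtain an isomorphism $L^2(M_I)\rightarrow L^2(M_J)$ which is a linear combination of operators $T_g$ with $g\in D^*$. By \S~\ref{Vanishing of correspondences} it vanishes on the nonzero space $W_{I,i}$, for any $i\in J-I$. This is a contradiction.
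\end{proof}

\end{document}
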